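\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ran}{ran}
\def\bC{\mathbb{C}}\def\bH{\mathbb{H}}\def\bP{\mathbb{P}}\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}\def\bS{\mathbb{S}}\def\bZ{\mathbb{Z}}
\def\cB{\mathcal{B}}\def\cD{\mathcal{D}}\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}
\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cM{\mathcal{M}}\def\cN{\mathcal{N}}
\def\cP{\mathcal{P}}\def\cR{\mathcal{R}}\def\cV{\mathcal{V}}\def\cW{\mathcal{W}}
\def\fa{\mathfrak{a}}\def\fH{\mathfrak{H}}\def\vS{\mathbf{S}}
\def\dG{\mathrm{d}\Gamma}\def\ii{\mathrm{i}}\def\1{\mathbf{1}}
\def\ph{\varphi}\def\wt{\widetilde}\def\wh{\widehat}

\title{Fragmented Condensation and the Anderson Tower for Spin-1 Bosons in the Gross-Pitaevskii Regime}
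\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $N$ spin-1 bosons on the three-dimensional torus with a repulsive, antiferromagnetic pair interaction whose scattering lengths are of order $N^{-1}$. We prove that the ground state is a spin singlet for large even $N$, and that the lowest eigenvalues form a rigid rotor spectrum with spacing of order $N^{-1}$. We also determine the excitation spectrum and expand the one-particle density matrix of the Gibbs state to second order. This derives the fragmented condensate predicted by Law, Pu and Bigelow from the many-body Hamiltonian.
\end{abstract}

\section{Introduction}

This paper concerns a dilute gas of $N$ bosons of spin one on $\Lambda=\bR^3/\bZ^3$, in the Gross-Pitaevskii (GP) scaling. Its Hamiltonian
\begin{equation}\label{eq:HN}
H_N=\sum_{i=1}^N(-\Delta_{x_i})+\sum_{1\le i<j\le N}\ \sum_{F=0}^2N^2V_F(N(x_i-x_j))\,(\bP_F)_{ij}
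\end{equation}
acts on $\fH_N=\bigotimes_{\rm sym}^NL^2(\Lambda;\bC^3)$. Here $\bP_F$ projects a pair of particles onto total spin $F$, and the potentials $V_F\in L^3(\bR^3)$ are non-negative, radial and compactly supported. We use the spin matrices $(s^\mu)_{\alpha\alpha'}=-\ii\varepsilon_{\mu\alpha\alpha'}$, $\mu=1,2,3$, and put $s^0=1$. The operator $H_N$ commutes with the total spin $\vS$. We write $E_N$ for its ground state energy and $E_N(S)$ for its lowest eigenvalue in the sector $\vS^2=S(S+1)$.

The scattering length $\fa_F$ of $V_F$ is given by
\begin{equation}\label{eq:a}
8\pi\fa_F=\big\langle V_F^{1/2},\big(1+V_F^{1/2}(-2\Delta)^{-1}V_F^{1/2}\big)^{-1}V_F^{1/2}\big\rangle_{L^2(\bR^3)}.
\end{equation}
The relevant coupling constants are
\[
g_0=\frac{8\pi}3(\fa_0+2\fa_2),\qquad g_1=g_2=g_3=\frac{8\pi}3(\fa_2-\fa_0).
\]
A constant, normalized spinor $u\in\bC^3$ has GP energy $\frac12\sum_{\mu=0}^3g_\mu\langle u,s^\mu u\rangle^2$. We treat the antiferromagnetic case $\fa_2>\fa_0$, which is realized in sodium. The minimizers are then the real unit vectors $n\in\bS^2$, up to a phase, so GP theory breaks the rotation symmetry.

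Ho \cite{Ho} and Ohmi and Machida \cite{OM} predicted that such a condensate has one branch of phonons and two branches of magnons. Law, Pu and Bigelow \cite{LPB} restricted all particles to one spatial orbital with a contact interaction, which reduces $H_N$ to $g_1\vS^2/2N$ plus a constant. The ground state of this model is a singlet for even $N$. It is \emph{fragmented}: its one-particle density matrix has three macroscopic eigenvalues. See also \cite{HY,KU}, the review \cite{SU} and the experiment \cite{EQDG}. The levels $g_1S(S+1)/2N$ are an example of Anderson's tower of states \cite{A}. The difficulty in justifying this picture lies in the energy scales. Short range correlations change the energy by order $N$ and Bogoliubov fluctuations by order one, whereas the singlet is selected by an energy of order $N^{-1}$.

For spinless bosons in the GP regime, condensation was proved in \cite{LS}, and with the optimal rate in \cite{BBCS2}. The excitation spectrum was found in \cite{BBCS1}; see \cite{HST,NT,BSS,Br,RT} for simplifications and extensions. Brennecke, Lee and Nam \cite{BLN} used this theory to expand the reduced density matrices of the Gibbs state, and \cite{DS} treats the leading order near the critical temperature. In these works the condensate is unique.

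Less is known for bosons with internal states. Spin-independent forces lead to fully polarized ground states \cite{EL}. Mixtures with fixed populations and the effective dynamics of spinor condensates were studied in \cite{MNO,MO}, and fragmentation in mean-field systems in \cite{DFO}. For lattice systems with long range order, the variational method of \cite{HL,KT} gives upper bounds on the energies in a tower. We know of no derivation of the singlet ground state, the tower or the excitation spectrum for \eqref{eq:HN}. The purpose of this paper is to prove all three.

To state the result, we define the effective Hamiltonian. Let $\Lambda_+^*=2\pi\bZ^3\setminus\{0\}$ and $\ph_p(x)=e^{\ii px}$. Let $a_p=(a_{p\alpha})_{\alpha=1}^3$ annihilate a particle of momentum $p$. We denote by $\cF_+$ the Fock space of the modes $p\in\Lambda_+^*$, and by $\cN_+$ its number operator. For $p\in\Lambda_+^*$ and $\mu=0,\dots,3$, put
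\[
\epsilon_{p\mu}=\sqrt{|p|^4+2g_\mu|p|^2},\qquad \nu_{p\mu}=\tfrac14\log\big(1+2g_\mu|p|^{-2}\big).
\]
On $L^2(\bS^2;\cF_+)$, with the normalized measure $dn$ on $\bS^2$, define
\begin{equation}\label{eq:Heff}
\wh b_{p\mu}=n\cdot s^\mu a_p,\qquad
\wh d_{p\mu}=\cosh(\nu_{p\mu})\wh b_{p\mu}+\sinh(\nu_{p\mu})\wh b_{-p\mu}^{\,*},\qquad
\bH=\sum_{p,\mu}\epsilon_{p\mu}\wh d_{p\mu}^{\,*}\wh d_{p\mu}.
\end{equation}
Rotations act jointly on $n$ and on the spins in $\cF_+$. They commute with $\bH$, and their generator is again called $\vS$. The effective Hamiltonian is
\[
\bH_N=\frac{g_1}{2N}\vS^2+\bH\qquad\text{on}\qquad
\wh\fH_N=\big\{\xi\in L^2(\bS^2;\cF_+):\xi(-n)=(-1)^{N-\cN_+}\xi(n)\big\}.
\]
In Section \ref{sec:fock} we define an explicit isometry $J:\fH_N\to\wh\fH_N$ that commutes with rotations.

We call $S$ \emph{admissible} if $S\equiv N$ modulo $2$, and we let $S_N\in\{0,1\}$ be the smallest admissible value. A \emph{multiplet} is an irreducible subspace for the spin rotations. The Gibbs state is $\rho_N=e^{-\beta H_N}/\tr e^{-\beta H_N}$; for $\beta=\infty$ it is the normalized projection onto the ground states. Its $k$-particle density matrix, of trace one, is $\rho_N^{(k)}$.

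\begin{theorem}\label{thm:main}
Let $0\le V_0,V_1,V_2\in L^3(\bR^3)$ be radial and compactly supported, with $\fa_2>\fa_0$.
\begin{enumerate}[a)]
\item For large $N$, the ground states of $H_N$ form a single multiplet, of spin $S_N$. Fix $A>0$. For large $N$ and all admissible $S\le A\sqrt N$, the lowest eigenspace in the sector of spin $S$ is a single multiplet, and
\begin{equation}\label{eq:tower}
\Big|E_N(S)-E_N-\frac{g_1}{2N}\big(S(S+1)-S_N(S_N+1)\big)\Big|\le\min\Big\{\frac{C_AS}N,\frac{C_S}{N^{3/2}}\Big\}.
\end{equation}
\item For every continuous, compactly supported $f:\bR\to\bR$,
\begin{equation}\label{eq:spec}
\lim_{N\to\infty}\big\|Jf(H_N-E_N)J^*-f(\bH_N)\big\|=0.
\end{equation}
\item Fix $0<\beta\le\infty$ and set
\[
m_p=m_{p0}+2m_{p1},\qquad m_{p\mu}=\frac{|p|^2+g_\mu}{2\epsilon_{p\mu}}\coth\frac{\beta\epsilon_{p\mu}}2-\frac12.
\]
Then, as $N\to\infty$ with $k$ fixed,
\begin{gather}
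\tr\Big|N\rho_N^{(1)}-\Big[\Big(N-\sum_{p\in\Lambda_+^*}m_p\Big)|\ph_0\rangle\langle\ph_0|+\sum_{p\in\Lambda_+^*}m_p|\ph_p\rangle\langle\ph_p|\Big]\otimes\frac{\1_{\bC^3}}3\Big|\to0,\label{eq:1pd}\\
\tr\Big|\rho_N^{(k)}-\int_{\bS^2}|\ph_0\otimes n\rangle\langle\ph_0\otimes n|^{\otimes k}\,dn\Big|\to0.\label{eq:kpd}
\end{gather}
If $\beta<\infty$, then also
\begin{equation}\label{eq:Z}
\frac{\beta g_1}N\tr e^{-\beta(H_N-E_N)}\to\prod_{p\in\Lambda_+^*}\big(1-e^{-\beta\epsilon_{p0}}\big)^{-1}\big(1-e^{-\beta\epsilon_{p1}}\big)^{-2}.
\end{equation}
\end{enumerate}
\end{theorem}

No smallness of the potentials is assumed. By \eqref{eq:spec} and the min-max principle, the eigenvalues of $H_N-E_N$ of order one agree with those of $\bH_N$ up to $o(1)$, with multiplicities and uniformly over the spin sectors. The latter have the form
\[
\frac{g_1}{2N}S(S+1)+\sum_{p\in\Lambda_+^*}\big(k_p\epsilon_{p0}+(k_p'+k_p'')\epsilon_{p1}\big),\qquad k_p,k_p',k_p''\in\{0,1,2,\dots\}.
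\]
In particular, the tower \eqref{eq:tower} is the entire spectrum below $E_N+\epsilon_*-o(1)$, where $\epsilon_*=\min_{p,\mu}\epsilon_{p\mu}$. For comparison with \cite{BLN}, note that the thermal part of $m_{p0}$ contains a factor $\epsilon_{p0}^{-1}$ which is missing from $\theta_p^2$ in the preprint of that paper.

The organizing idea comes from \cite{BLN}. One cuts the spectrum at a fixed excitation energy and compares the whole spectral subspace below the cutoff with that of an effective Hamiltonian. Coercivity controls the remainder, and the cutoff is removed after $N\to\infty$. In our problem this subspace has dimension of order $N$ and contains gaps of order $N^{-1}$, so we make the comparison through commutators. The order parameter has size $N$, but after a small correction its commutator with $H_N-g_1\vS^2/2N$ has size one. This determines the level spacings up to $O(N^{-1})$. A double commutator as in \cite{HL,KT}, which we estimate by polynomial interpolation, gains a further factor $N^{-1/2}$.

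Several other tools are borrowed. The completion of squares in Section \ref{sec:ren} is a matrix-valued version of those in \cite{NNRT,Br,BBCO}, and the trial state there goes back to \cite{GA}. Observables corrected by the scattering solution appear in \cite{Br,BK}. The map $J$ combines the excitation map of \cite{LNSS} with the rotor picture of \cite{BSD}. All estimates that we need are proved below.

The theorem does not cover hard cores or the thermodynamic limit, and we do not compute the term of order one in $E_N$. In the thermodynamic limit the gap $\epsilon_*$ closes, and our argument for isolating the tower no longer applies.

\section{Preliminary Results}

This section sets up the notation and proves the a priori bounds and commutator estimates. Constants are independent of $N$. Unless stated otherwise, they may depend on all fixed parameters.

\subsection{Fock Space Formalism}\label{sec:fock}

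We suppress spin indices where they play no role, and $O^\#$ stands for $O$ or $O^*$. For one- and two-particle operators we write $\dG(q)=\sum_iq_i$ and $\Gamma(X)=\sum_{i<j}X_{ij}$. With $\cN_p=a_p^*\cdot a_p$, set
\[
\cK=\sum_p|p|^2\cN_p,\quad\cK_{\le K}=\sum_{|p|\le K}|p|^2\cN_p,\quad\cN_{>K}=\sum_{|p|>K}\cN_p,\quad\cM=\sum_p|p|^{1/2}\cN_p.
\]

Identify the Fock space of the three zero modes with the completed space of polynomials in $z\in\bR^3$, so that $a_{0\alpha}^*=z_\alpha$ and $a_{0\alpha}=\partial_{z_\alpha}$. Its $m$-particle space is spanned by the polynomials $|z|^{m-l}\chi(z)$, where $\chi$ is harmonic and homogeneous of degree $l\le m$, and $m-l$ is even. Their norms are
\[
\big\||z|^{m-l}\chi\big\|^2=(m-l)!!\,(m+l+1)!!\,\|\chi\|^2_{L^2(\bS^2)}.
\]
For $m=l$ this follows from Schur's lemma and the example $\chi=(z_1+\ii z_2)^l$. The general case follows from $\Delta(|z|^{m-l}\chi)=(m-l)(m+l+1)|z|^{m-l-2}\chi$. We define
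\[
J\big(|z|^{m-l}\chi\otimes\xi\big)=\sqrt{(m-l)!!\,(m+l+1)!!}\ \chi|_{\bS^2}\otimes\xi,\qquad\xi\in\cF_+.
\]
For each $N$, this is an isometry from $\fH_N$ into $\wh\fH_N$. It commutes with rotations and with $a_p^\#$ for $p\ne0$. Let $\cL$ multiply spherical harmonics by their degree, and let $\vS_0$ be the spin of the zero modes. Then $J\vS_0^2=\cL(\cL+1)J$, and $\cL+\cN_+\le N$ on $J\fH_N$.

\begin{lemma}\label{lm:sub}
Let $\pi$ be a product of $j$ factors $N^{-1/2}a_{0\alpha}^\#$, and let $\wh\pi$ be the product of the corresponding coordinates $n_\alpha$. For $\Psi\in\fH_N$,
\[
\|(J\pi-\wh\pi J)\Psi\|\le C_jN^{-1}\|(\cL+\cN_++1)J\Psi\|.
\]
\end{lemma}

\begin{proof}
Write $n_\alpha=n_\alpha^++n_\alpha^-$, where the contractions $n_\alpha^\pm$ change $\cL$ by $\pm1$. On vectors of degree $l$ with $m$ particles in the zero modes, the definition of $J$ gives
\[
Ja_{0\alpha}^*=\big(\sqrt{m+l+3}\ n_\alpha^++\sqrt{m-l+2}\ n_\alpha^-\big)J.
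\]
Taking adjoints gives $Ja_{0\alpha}=(\sqrt{m-l}\ n_\alpha^++\sqrt{m+l+1}\ n_\alpha^-)J$. Now use $|m-N|\le\cN_++j$ and $|\sqrt{x/N}-1|\le|x-N|/N$, and replace the factors one at a time. Each factor is uniformly bounded, commutes with $\cN_+$ and changes $\cL$ by one.
\end{proof}

We also record some properties of $\bH$. At fixed $n$, we have $\wh b_{p0}=n\cdot a_p$ and $(\wh b_{p\mu})_{\mu\ge1}=-\ii\,n\times a_p$. The first operator and the two components of the second orthogonal to $n$ form a complete family of canonical annihilation operators. Since $\sum\nu_{p\mu}^2<\infty$, the Bogoliubov transformation in \eqref{eq:Heff} is unitarily implemented. Hence the fibre $\bH(n)$ is equivalent to a free Hamiltonian with dispersions $\epsilon_{p0},\epsilon_{p1},\epsilon_{p1}$. Its normalized ground state is
\[
\Omega(n)=c\exp\Big(-\frac12\sum_{p,\mu}\tanh(\nu_{p\mu})\,\wh b_{p\mu}^{\,*}\wh b_{-p\mu}^{\,*}\Big)|0\rangle.
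\]
The function $\Omega$ is rotation invariant, even in $n$, and supported on even values of $\cN_+$.

Let $\bQ_\lambda=\1(\bH=\lambda)$ on $\wh\fH_N$. The range of $\bQ_0$ is spanned by the vectors $\chi\Omega$, where $\chi$ is a spherical harmonic of admissible degree. The spin of $\chi\Omega$ equals that degree. Each $\cN_+\bQ_\lambda$ is bounded, and
\begin{equation}\label{eq:ladder}
\wh d_{p\mu}\bQ_\lambda=\bQ_{\lambda-\epsilon_{p\mu}}\wh d_{p\mu},\qquad
\lambda\bQ_\lambda=\sum_{p,\mu:\ \epsilon_{p\mu}\le\lambda}\epsilon_{p\mu}\,\wh d_{p\mu}^{\,*}\,\bQ_{\lambda-\epsilon_{p\mu}}\wh d_{p\mu}.
\end{equation}
The sum is finite. Finally, $\cM$ is rotation invariant and has compact resolvent on $\cF_+$, so
\begin{equation}\label{eq:tight}
\lim_{R\to\infty}\big\|\1(\bH>R)(\cM+1)^{-1/2}\big\|=0.
\end{equation}

\subsection{Renormalization of $H_N$}\label{sec:ren}

Write $H_N=\cK+\Gamma(V_N)$ and $h=-\Delta_{x_1}-\Delta_{x_2}$. Fix cutoffs $0\le K\le M$, independent of $N$. Let $P$ project onto momenta $|p|\le K$, and let $\Pi=P\otimes P$. Let $\Pi_M$ project onto pairs with $|p_1|>M$ and $|p_2|>M$. Since $\|V_N\|_{L^1}\le C/N$,
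\begin{equation}\label{eq:VP}
\|V_N^{1/2}(P\otimes1)\|\le CN^{-1/2}.
\end{equation}
With $G=\Pi_Mh^{-1}$, define
\begin{gather*}
t=V_N^{1/2}\big(1+V_N^{1/2}GV_N^{1/2}\big)^{-1}V_N^{1/2},\qquad\omega=Gt\Pi,\qquad Y=1-\Pi+\omega,\\
T=\Pi t\Pi,\qquad T'=(1-\Pi-\Pi_M)t\Pi,\qquad\cV_Y=\Gamma(Y^*V_NY)\ge0.
\end{gather*}
These operators conserve total momentum and commute with spin rotations and particle exchange. The resolvent identity $V_NGt=V_N-t$ gives
\begin{equation}\label{eq:scat}
V_N=V_NY+t\Pi=Y^*V_N+\Pi t,\qquad V_N\Pi=T+T'+(h+V_N)\omega.
\end{equation}
The finite rank operator $\omega$ has range in $H^1$. Since $h\omega=\Pi_MV_N(\Pi-\omega)$ and $V_N\in L^3$, its range is even in $H^2$. This justifies the operator manipulations below.

\begin{lemma}\label{lm:t}
The matrix elements of $t$ between plane waves are bounded by $C/N$, uniformly in $K$, $M$ and the momenta. Between fixed pairs of plane waves with equal total momentum, they equal $8\pi N^{-1}\sum_F\fa_F\bP_F+O(N^{-2})$.
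\end{lemma}

\begin{proof}
The first claim follows from $0\le t\le V_N$. At total momentum $u$, the operator $G$ is convolution in the relative coordinate with
\[
G_u(x)=\sum_{k:\ |k|,|u-k|>M}\frac{e^{\ii kx}}{|k|^2+|u-k|^2}=\frac1{8\pi|x|}+O(1),\qquad|x|\le\tfrac14.
\]
Indeed, up to finitely many Fourier modes, $G_u$ is the periodic Coulomb kernel if $u=0$. If $u\ne0$, it is the periodization of $e^{\ii ux/2-|u||x|/2}/(8\pi|x|)$. Fix the channel $F$ and rescale $x$ unitarily by $N$. Then $V_N^{1/2}GV_N^{1/2}$ becomes $V_F^{1/2}(-2\Delta)^{-1}V_F^{1/2}+O(N^{-1})$ in operator norm. The vector $V_N^{1/2}e^{\ii kx}$ becomes $N^{-1/2}(V_F^{1/2}+O(N^{-1}))$ in $L^2$. Now use \eqref{eq:a}.
\end{proof}

The lemma has two consequences. First, let $X=\Pi X\Pi$ commute with particle exchange, with $\|X\|\le2$. Then $\Gamma(\omega X)$ is a sum of at most $C_K$ terms
\begin{equation}\label{eq:struct}
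N^{-1}Z^*a_ma_{m'},\qquad Z^*=\sum_{k:\ |k|,|u-k|>M}z_k\,a_k^*a_{u-k}^*,\qquad|z_k|\le C_K|k|^{-2},
\end{equation}
with $|m|,|m'|\le K$ and $|u|\le2K$. Here and below, $C_K$ does not depend on $M$. In particular,
\begin{equation}\label{eq:om}
\|\Gamma(\omega X)^\#\Psi\|\le C_K(1+M)^{-1/2}\|(\cN_++1)\Psi\|.
\end{equation}

Second, $8\pi\sum_F\fa_F\bP_F$ agrees with $\sum_\mu g_\mu s^\mu\otimes s^\mu$ in the channels $F=0,2$. A bosonic pair with $F=1$ is spatially antisymmetric and does not feel a contact interaction. With $\Sigma_{k\mu}=\dG(Pe^{-\ii kx}s^\mu P)$, we obtain
\begin{equation}\label{eq:T}
\Gamma(T)=\frac1{2N}\sum_{\mu=0}^3g_\mu\sum_{|k|\le2K}\Sigma_{k\mu}^*\Sigma_{k\mu}+\dG\big(O(N^{-1})\big)+\Gamma\big(O(N^{-2})\big).
\end{equation}
The last two terms are uniformly bounded. So are their commutators with $\dG(q)$ for bounded $q$.

\begin{proposition}\label{prop:coer}
Let $\cW=H_N-E_N+1$.
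\begin{enumerate}[a)]
\item We have $E_N=g_0N/2+O(1)$. For admissible $S\le N$, we have $E_N(S)\le E_N+g_1S(S+1)/N+C$.
\item For all fixed $0\le K\le M$,
\begin{equation}\label{eq:coer}
\cN_++\cM+\cV_Y+N^{-1}(\vS^2+\vS_0^2)\le C\cW.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: completing the squares.} By \eqref{eq:scat}, $V_N=Y^*V_NY+\Pi tY+t\Pi$. Since $\Pi t\omega=\omega^*h\omega$, this reads
\[
V_N=Y^*V_NY+T+T'+T'^*+h\omega+\omega^*h+\omega^*h\omega.
\]
Set $\gamma_k=[a_k,\Gamma(\omega)]$, which vanishes for $|k|\le M$, and
\[
\cD=\sum_{|k|>M}|k|^2(a_k+\gamma_k)^*(a_k+\gamma_k).
\]
We have $\sum_k|k|^2a_k^*\gamma_k=\Gamma(h\omega)$ and $\sum_k|k|^2\gamma_k^*\gamma_k=\Gamma(\omega^*h\omega)+\cR$, where $\cR$ is the normally ordered sextic part. Therefore
\begin{equation}\label{eq:id}
H_N=\cK_{\le M}+\cD+\cV_Y+\Gamma(T)+\Gamma(T'+T'^*)-\cR.
\end{equation}
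By \eqref{eq:struct}, $\cR$ is a sum of at most $C_K$ terms
\[
N^{-2}\sum_k|k|^2\,\overline{z_k}z_k'\ a_m^*a_{m'}^*a_{u'-k}^*a_{u-k}a_la_{l'},\qquad|u-k|,|u'-k|>M.
\]
Cauchy-Schwarz gives
\begin{equation}\label{eq:R}
\pm\cR\le C_K(1+M)^{-2}\cN_+,\qquad
\gamma_k^*\gamma_k\le C_K|k|^{-4}\Big(1+\sum_{j:\ |j|>M,\ |j+k|\le2K}\cN_j\Big).
\end{equation}
Writing $a_k=(a_k+\gamma_k)-\gamma_k$, we deduce
\begin{equation}\label{eq:D}
\cM\le C(\cD+\cN_++1),\qquad\text{and}\qquad\cD\ge\tfrac14M^2\cN_{>M}-C\quad\text{if }M\ge M_0(K).
\end{equation}

\emph{Step 2: the term $T'$.} For vectors in the range of $\1(\cK_{\le K}\le\Theta N)$, we claim
\begin{equation}\label{eq:Tp}
\pm\Gamma(T'+T'^*)\le C_0(1+K)(1+\Theta)\cN_{>K/3}+C,
\end{equation}
where $C_0$ is independent of $K$, $M$ and $\Theta$. All momenta in $T'$ have length at most $M+2K$. By Lemma \ref{lm:t}, we may thus replace $t$ by the contact interaction, at a cost $O(1)$.

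The outgoing momenta range over four product sets, given in terms of their lengths by
\[
(K,M]\times(K,\infty),\quad(M,\infty)\times(K,M],\quad(K,\infty)\times[0,K],\quad[0,K]\times(K,\infty).
\]
In the last two cases, momentum conservation forces one of the three low momenta to exceed $K/3$. We split according to the first one that does. Put $\psi_I(x)=\sum_{p\in I}a_pe^{\ii px}$. We are left with an absolutely bounded number of particle conserving terms
\[
N^{-1}\int_\Lambda\psi_{I_1}^\#\psi_{L_1}^\#\psi_{I_2}^\#\psi_{L_2}^\#\,dx,
\]
with finite sets $I_j\subset\{|p|>K/3\}$ and $L_j\subset\{|p|\le K\}$. Reordering the factors costs $O(1)$. Normal ordering gives $\|\psi_I^\#\psi_L^\#\Psi\|^2\le\|\psi_L\psi_I\Psi\|^2+CN\|\Psi\|^2$, for either order of the factors on the left. Moreover,
\[
\psi_L^*(x)\psi_L(x)\le\Big(\sum_{|p|\le K}\frac1{1+|p|^2}\Big)(N+\cK_{\le K}),
\]
and the sum is $O(1+K)$. Since $\psi_I$ does not increase $\cK_{\le K}$, Cauchy-Schwarz and integration over $x$ prove \eqref{eq:Tp}.

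\emph{Step 3: lower bound.} Keep only $k=0$ in \eqref{eq:T}, and use $\Sigma_{00}=N-\cN_{>K}$. This gives
\begin{equation}\label{eq:Tlow}
\Gamma(T)\ge\frac{g_0N}2-g_0\cN_{>K}+\frac{g_1}{2N}\sum_{\mu\ge1}\Sigma_{0\mu}^2-C.
\end{equation}
Take $\Theta=g_0+4$. Choose $K$ with $g_0+C_0(1+K)(1+\Theta)\le K^2/72$, and then choose $M$ large. By \eqref{eq:D},
\[
\cK_{\le M}+\cD\ge\frac14\sum_p\min\{|p|^2,M^2\}\cN_p-C.
\]
Hence \eqref{eq:id}--\eqref{eq:Tlow} give $H_N\ge g_0N/2+\cN_+-C$ on vectors with $\cK_{\le K}\le\Theta N$. On vectors with $\cK_{\le K}\ge\Theta N/2$, the same bound follows from $H_N\ge\cK$.

Let $f_1^2+f_2^2=1$ be a smooth partition of unity in the variable $\cK_{\le K}/N$, subordinate to these two regions. Both functions commute with $\cK$ and $\cN_+$. To estimate the localization error, write $f_j=f_j'+r$, where $f_j'$ is evaluated without the kinetic energy of particles $1$ and $2$. Then $f_j'$ commutes with $r$ and $(V_N)_{12}$. Also $\|r\|\le C/N$, and $r$ vanishes when both momenta exceed $K$. By \eqref{eq:VP}, $\|(V_N)_{12}^{1/2}r^i\|\le CN^{-i-1/2}$ for $i=1,2$. For normalized $\Psi$, it follows that
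\[
|\langle\Psi,[f_j,[f_j,H_N]]\Psi\rangle|\le CN^{-3/2}\langle\Psi,H_N\Psi\rangle^{1/2}+CN^{-1}.
\]
The IMS formula now yields, on all of $\fH_N$,
\begin{equation}\label{eq:bec}
H_N\ge g_0N/2+\cN_+/2-C.
\end{equation}

\emph{Step 4: upper bound.} Take $K=0$ and $M\ge M_0(0)$. Let $\Phi$ have spin $S$ and all its particles in the zero modes. Let $\Psi$ be the normalization of $e^{-\Gamma(\omega)}\Phi$; it also has spin $S$. Since $\gamma_k$ commutes with $\Gamma(\omega)$, we have $(a_k+\gamma_k)\Psi=0$ for all $k\ne0$. So $\cK_{\le M}$ and $\cD$ have expectation zero, and \eqref{eq:D} gives $\langle\Psi,\cN_+\Psi\rangle\le C$.

To bound $\cV_Y$, write
\[
Y=P\otimes P^\perp+P^\perp\otimes P+(P^\perp\otimes P^\perp+\omega).
\]
The first two terms contribute at most $C\cN_+$, by \eqref{eq:VP}. Set $\psi_+=\psi_{\Lambda_+^*}$ and $\gamma(x)=\sum_k\gamma_ke^{\ii kx}$. The third term produces the pair amplitude
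\[
\big(\psi_+(x)\psi_+(y)+[\psi_+(x),\gamma(y)]\big)\Psi=\gamma(y)\gamma(x)\Psi.
\]
Its norm is at most $C\|(\cN_++1)\Psi\|$, uniformly in $x$ and $y$, because $(z_k)\in\ell^2$. Integrating its square against $V_N$ and using $\cN_+\le N$, we find $\langle\Psi,\cV_Y\Psi\rangle\le C$.

Finally, $\vS_0^2\le2\vS^2+CN\cN_+$. Inserting \eqref{eq:T}, \eqref{eq:R} and \eqref{eq:Tp} into \eqref{eq:id} gives
\[
E_N(S)\le g_0N/2+g_1S(S+1)/N+C.
\]
Together with \eqref{eq:bec}, this proves a) and the bound $\cN_+\le C\cW$.

For arbitrary $K\le M$, use \eqref{eq:Tp} with $\Theta=K^2$, which imposes no restriction. Then \eqref{eq:id}, \eqref{eq:R} and \eqref{eq:Tlow} show that
\[
\cD+\cV_Y+N^{-1}\sum_{\mu\ge1}\Sigma_{0\mu}^2\le C\cW.
\]
The components of $\vS$ and $\vS_0$ differ from $\Sigma_{0\mu}$ by operators whose squares are at most $N\cN_+$. With \eqref{eq:D}, this proves b).
\end{proof}

\subsection{Commutators with Basic Observables}

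Set $\|\Psi\|_*=\|\cW^{1/2}\Psi\|$. We write $B=O_*(c)$ if
\[
|\langle\Phi,B\Psi\rangle|\le Cc\,\|\Phi\|_*\|\Psi\|_*\qquad\text{for all }\Phi,\Psi.
\]
If $B$ changes $\cN_+$ by a bounded amount and $\|B\Psi\|\le C\|(\cN_++1)\Psi\|$, then $B=O_*(1)$. This applies to $\Gamma(\omega X)$. It also gives the following rule.
\begin{itemize}
\item[(M)] A particle conserving monomial of degree $2j$ with coefficient $O(N^{1-j})$ is $O_*(1)$ if at least two of its factors carry non-zero momentum.
\end{itemize}

\begin{lemma}\label{lm:comm}
Let $q=PqP$ with $\|q\|\le1$. Put $q_{12}=q\otimes1+1\otimes q$, $X=\Pi q_{12}$ and
\[
Q=\dG(q),\qquad\wt Q=Q-\Gamma(\omega X+X\omega^*).
\]
Then $\wt Q-Q=O_*(1)$, and
\[
[H_N,Q]=[\cK+\Gamma(T),Q]+O_*(N^{1/2}),\qquad[H_N,\wt Q]=[\cK+\Gamma(T),Q]+O_*(1).
\]
\end{lemma}

\begin{proof}
The first claim follows from \eqref{eq:om}. For the others it suffices to prove
\begin{equation}\label{eq:half}
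\begin{split}
\Gamma(V_Nq_{12})&=\Gamma(TX)+O_*(N^{1/2}),\\
\Gamma(V_Nq_{12})&=\Gamma(TX)+[H_N,\Gamma(\omega X)]+O_*(1),
\end{split}
\end{equation}
and to subtract the adjoints of the same relations for $q^*$.

Split $q_{12}=X+X'$, where $X'=q\otimes P^\perp+P^\perp\otimes q$, and insert $V_N=Y^*V_N+\Pi t$. By \eqref{eq:VP} and \eqref{eq:coer},
\begin{gather*}
\|(V_N^{1/2}Y)_{12}\Phi\|\le CN^{-1}\|\Phi\|_*,\\
\|(V_N^{1/2}X)_{12}\Psi\|\le CN^{-1/2}\|\Psi\|,\qquad
\|(V_N^{1/2}X')_{12}\Psi\|\le CN^{-1}\|\Psi\|_*.
\end{gather*}
Thus $\Gamma(Y^*V_NX)=O_*(N^{1/2})$ and $\Gamma(Y^*V_NX')=O_*(1)$.

The operators $\Gamma(\Pi tX')$ and $\Gamma(T'X)$ are finite sums of quartic monomials with coefficients $O(N^{-1})$. Each monomial contains a momentum larger than $K$. If its other three momenta vanished, $q$ would map the zero mode to a momentum larger than $K$, which is impossible. By (M), both operators are $O_*(1)$. This proves the first line of \eqref{eq:half}. By the last identity in \eqref{eq:scat}, it also shows that
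\[
\Gamma(V_Nq_{12})=\Gamma(TX)+\Gamma((h+V_N)\omega X)+O_*(1).
\]

Now commute $H_N$ through the terms \eqref{eq:struct}. We get
\[
[H_N,\Gamma(\omega X)]=\Gamma((h+V_N)\omega X)+\cB_1+\cB_2,
\]
where
\[
\cB_1=\sum_{i,j,l\text{ distinct}}(V_N)_{il}(\omega X)_{ij},\qquad\cB_2=\sum N^{-1}Z^*[\cK+\Gamma(V_N),a_ma_{m'}].
\]
It remains to show that both are $O_*(1)$.

In $\cB_1$, insert $V_N=Y^*V_N+\Pi t$. Let $\psi(x)=\sum_pa_pe^{\ii px}$ and $\gamma_X(x)=[\psi(x),\Gamma(\omega X)]$. By \eqref{eq:struct}, $\|\gamma_X(x)\Xi\|\le C\|(\cN_++1)^{1/2}\Xi\|$ for vectors with at most $N$ particles. By Cauchy-Schwarz, the part with $Y^*V_N$ is bounded by
\[
C\langle\Phi,\cV_Y\Phi\rangle^{1/2}\Big(\int|V_N(x-y)|\,\|\gamma_X(x)\psi(y)\Psi\|^2\,dx\,dy\Big)^{1/2}\le C\|\Phi\|_*\|\Psi\|_*.
\]
The part with $\Pi t$ is a finite sum of terms
\[
N^{-2}\sum_{k:\ |k|,|u-k|>M}c_k\,a_l^*a_{l'}^*a_{u-k}^*a_{l+l'-k}a_ma_{m'},\qquad|c_k|\le C.
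\]
By Cauchy-Schwarz in $k$, the summands with $k\ne l+l'$ give at most $C\|\cN_+^{1/2}\Phi\|\|\cN_+^{1/2}\Psi\|$. If $k=l+l'$, then $l$ or $l'$ is non-zero, and (M) applies.

In $\cB_2$, insert $V_N=t\Pi+V_NY$. The operator $N^{-1}[\cK+\Gamma(t\Pi),a_ma_{m'}]$ involves finitely many modes and is uniformly bounded on $\fH_N$. It changes $\cN_+$ by a bounded amount, so its product with $Z^*$ is $O_*(1)$. For a vector $\Xi$ with $N$ or $N-1$ particles, \eqref{eq:VP} gives
\[
\|[\Gamma(V_NY),a_m]\Xi\|\le N^{3/2}\|(P\otimes1)V_N^{1/2}\|\,\|(V_N^{1/2}Y)_{12}\Xi\|\le C\langle\Xi,\cV_Y\Xi\rangle^{1/2}.
\]
Since $a_m^*\cV_Ya_m\le N\cV_Y$, we obtain $\|[\Gamma(V_NY),a_ma_{m'}]\Psi\|\le CN^{1/2}\|\Psi\|_*$. Finally, $\|Z\Phi\|\le C\|\cN_+\Phi\|\le CN^{1/2}\|\Phi\|_*$. Hence $\cB_2=O_*(1)$.
\end{proof}

We apply this lemma to three kinds of observables. Let $\cP_\zeta=\1(H_N\le E_N+\zeta)$, and define
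\begin{gather*}
H_N'=H_N-E_N-\frac{g_1}{2N}\vS^2,\qquad Q_e=(e\cdot a_0^*)(e\cdot a_0)\quad(e\in\bS^2),\\
b_{p\mu}=N^{-1/2}a_0^*\cdot s^\mu a_p,\qquad d_{p\mu}=\cosh(\nu_{p\mu})b_{p\mu}+\sinh(\nu_{p\mu})b_{-p\mu}^*.
\end{gather*}
The operator $Q_e$ is the order parameter. It changes the total spin by at most two, while $d_{p\mu}$ changes it by at most one. By \eqref{eq:coer}, $H_N'\cP_\zeta$ is uniformly bounded.

\begin{lemma}\label{lm:obs}
Fix $\zeta\ge0$.
\begin{enumerate}[a)]
\item We have $\|\cN_+\cP_\zeta\|\le C$.
\item Fix $p,\mu$ and write $d=d_{p\mu}$, $\epsilon=\epsilon_{p\mu}$. For every sufficiently large fixed $\zeta'$, the operators
\[
(1-\cP_{\zeta'})d^\#\cP_\zeta,\qquad\cP_{\zeta'}\big([H_N,d]+\epsilon d\big)\cP_\zeta,\qquad(Jd^\#-\wh d^{\,\#}J)\cP_\zeta
\]
tend to zero in norm. The same holds with $H_N'$ in place of $H_N$.
\item Define $\wt Q_e$ with $K=M=0$. Uniformly in $e$,
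\[
[H_N,Q_e]=O_*(N^{1/2}),\qquad[H_N',\wt Q_e]=O_*(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $[H_N,B]=\lambda B+O_*(c)$, and put $B'=(1-\cP_{\zeta'})B\cP_\zeta$. Then $\cW B'=B'(\cW+\lambda)+(1-\cP_{\zeta'})O_*(c)\cP_\zeta$. Multiplying by $\cW^{-1/2}$ gives
\[
\|\cW^{1/2}B'\|\le\frac{\zeta+1+|\lambda|}{\zeta'+1}\|\cW^{1/2}B'\|+Cc.
\]
The left side is finite for the operators used here. So for large $\zeta'$,
\begin{equation}\label{eq:syl}
\|(1-\cP_{\zeta'})B\cP_\zeta\|\le Cc.
\end{equation}

For a), use Lemma \ref{lm:comm} with $K=0$ and $q=P$. Then
\[
B=N-\wt Q=\cN_++2\Gamma(\omega+\omega^*)
\]
satisfies $B=O_*(1)$ and $[H_N,B]=O_*(1)$. By \eqref{eq:syl}, $\|B\cP_\zeta\|\le C$. For large $M$, \eqref{eq:om} gives $\|(B-\cN_+)\Psi\|\le\frac12\|(\cN_++1)\Psi\|$, which proves a).

For b), take $K=M=|p|$. Clearly $[\cK,b_{p\mu}]=-|p|^2b_{p\mu}$. By \eqref{eq:T},
\[
[\Gamma(T),b_{p\mu}]=\frac1{2N}\sum_{k,\mu'}g_{\mu'}\big\{\Sigma_{k\mu'},[\Sigma_{-k\mu'},b_{p\mu}]\big\}+O(N^{-1/2}).
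\]
The term $(k,\mu')=(0,0)$ vanishes. For all other terms, \eqref{eq:coer} gives $\|\Sigma_{k\mu'}^\#\Psi\|\le CN^{1/2}\|\Psi\|_*$. Moreover,
\[
[\Sigma_{-k\mu'},b_{p\mu}]=-\delta_{kp}N^{-1/2}a_0^*\cdot s^\mu s^{\mu'}a_0+R,\qquad\|R^\#\Psi\|\le C\|\Psi\|_*.
\]
The difference $\Sigma_{p\mu'}-N^{1/2}(b_{p\mu'}+b_{-p\mu'}^*)$ is quadratic in non-zero modes. Hence
\[
[\Gamma(T),b_{p\mu}]=-\frac12\sum_{\mu'}g_{\mu'}\big\{b_{p\mu'}+b_{-p\mu'}^*,\,N^{-1}a_0^*\cdot s^\mu s^{\mu'}a_0\big\}+O_*(N^{-1/2}).
\]
Each monomial here contains exactly one factor $a_{\pm p}^\#$, which we move onto the left vector. By Lemma \ref{lm:sub} and \eqref{eq:coer}, replacing $N^{-1/2}a_0^\#$ by $n$ then costs $O_*(N^{-1/2})$. For $\mu,\mu'\ge1$,
\[
n\cdot s^\mu n=0,\qquad n\cdot s^\mu s^{\mu'}n=\delta_{\mu\mu'}-n_\mu n_{\mu'},\qquad\sum_{\mu'\ge1}n_{\mu'}\wh b_{p\mu'}=0.
\]
Using these identities and undoing the replacement, we get
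\[
[\Gamma(T),b_{p\mu}]=-g_\mu(b_{p\mu}+b_{-p\mu}^*)+O_*(N^{-1/2}).
\]

The operator $N^{1/2}d$ is a fixed one-body operator. Let $\wt d$ be the corresponding correction of $d$ from Lemma \ref{lm:comm}. By the choice of $\nu_{p\mu}$,
\[
[H_N,\wt d\,]=-\epsilon\wt d+O_*(N^{-1/2}).
\]
By \eqref{eq:om} and a), $\|(\wt d-d)^\#\cP_\zeta\|\le CN^{-1/2}$. With \eqref{eq:syl}, this proves the first two claims in b). We may replace $H_N$ by $H_N'$, because
\[
N^{-1}[\vS^2,d]=N^{-1}\sum_\mu\{S^\mu,[S^\mu,d]\}=O_*(N^{-1/2}).
\]
For the third claim, put $D=\cL+\cN_++1$, which is at most $N+1$ on $J\fH_N$. For normalized $\Psi\in\ran\cP_\zeta$, Lemma \ref{lm:sub} gives
\[
\|(Jd^\#-\wh d^{\,\#}J)\Psi\|^2\le\frac C{N^2}\|D(\cN_++1)^{1/2}J\Psi\|^2\le\frac CN\|DJ\Psi\|\,\|(\cN_++1)\Psi\|\le CN^{-1/2}.
\]

For c), equation \eqref{eq:T} with $K=0$ gives
\[
[\cK+\Gamma(T),Q_e]=\frac{g_1}{2N}[\vS_0^2,Q_e]+O(1).
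\]
This is $O_*(N^{1/2})$, since $\|[S_0^\mu,Q_e]\|\le CN$ and $\|S_0^\mu\Psi\|\le CN^{1/2}\|\Psi\|_*$. Next,
\[
N^{-1}[\vS^2-\vS_0^2,Q_e]=2N^{-1}[\vS_0,Q_e]\cdot(\vS-\vS_0)=O_*(1).
\]
Since $\omega$ is rotation invariant, \eqref{eq:om} gives $\|[S^\mu,\wt Q_e-Q_e]\Psi\|\le CN^{1/2}\|\Psi\|_*$. Hence $N^{-1}[\vS^2,\wt Q_e-Q_e]=O_*(1)$ as well. Lemma \ref{lm:comm} now implies c).
\end{proof}

\section{Tower of states}\label{sec:tower}

In this section we prove Theorem \ref{thm:main} a). We first locate the tower multiplets and then compare their energies. Let $\1_S$ be the projection onto total spin $S$.

\begin{lemma}\label{lm:vac}
Fix $\zeta$. Let $\Psi$ be a normalized eigenvector of $H_N$ with spin $S$ and eigenvalue $E\le E_N+\zeta$. Suppose that
\begin{equation}\label{eq:loc}
E\le E_N(S')+\tfrac34\epsilon_*\qquad\text{whenever }|S'-S|\le1.
\end{equation}
Then the following holds for large $N$, uniformly in $\Psi$. The spin $S$ is admissible, and $\|J\Psi-\chi\Omega\|=o(1)$ for a normalized spherical harmonic $\chi$ of degree $S$. For each sign with $S\pm2\ge0$, there is $e\in\bS^2$ such that
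\begin{equation}\label{eq:raise}
\|\1_{S\pm2}Q_e\Psi\|\ge N/10.
\end{equation}
\end{lemma}

\begin{proof}
Fix $p,\mu$. Lemma \ref{lm:obs} b) gives $(H_N-E+\epsilon_{p\mu})\cP_{\zeta'}d_{p\mu}\Psi=o(1)$. By \eqref{eq:loc}, the operator in brackets is at least $\epsilon_*/4$ in the spin sectors that occur. So $d_{p\mu}\Psi=o(1)$ and $\wh d_{p\mu}J\Psi=o(1)$.

By \eqref{eq:ladder}, $\bQ_\lambda J\Psi=o(1)$ for each $\lambda>0$. With \eqref{eq:tight} and \eqref{eq:coer}, we get $J\Psi=\bQ_0J\Psi+o(1)$. The description of $\ran\bQ_0$ in Section \ref{sec:fock} proves the first two claims.

Lemma \ref{lm:sub} now gives $N^{-1}JQ_e\Psi=(e\cdot n)^2\chi\Omega+o(1)$. We have
\[
\int_{\bS^2}(e\cdot n)^2(e\cdot n')^2\,de=\frac{1+2(n\cdot n')^2}{15}.
\]
Let $P_l$ denote the Legendre polynomials. By the Funk-Hecke formula, $\int\|\1_{S\pm2}(e\cdot n)^2\chi\|^2de$ is the coefficient of $P_{S\pm2}$ in $\frac2{15}x^2P_S(x)$. For the two signs, this coefficient is
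\[
\frac2{15}\,\frac{(S+1)(S+2)}{(2S+1)(2S+3)}\qquad\text{and}\qquad\frac2{15}\,\frac{S(S-1)}{(2S+1)(2S-1)}.
\]
It is at least $(2/15)^2$ whenever $S\pm2\ge0$. This proves \eqref{eq:raise}.
\end{proof}

\begin{lemma}\label{lm:gap}
Fix $A$, and let $N$ be large.
\begin{enumerate}[a)]
\item Let $S\le A\sqrt N$ be admissible and $|S'-S|\le2$. The spectral subspace of spin $S'$ and energy at most $E_N(S)+\epsilon_*/2$ is one multiplet if $S'$ is admissible. It is trivial otherwise.
\item There is a rotation equivariant isometry $\chi\mapsto\Psi_\chi$ from the span of the spherical harmonics of admissible degree at most $A\sqrt N$ onto the sum of the corresponding lowest multiplets. It satisfies
\begin{equation}\label{eq:close}
\sup_{\|\chi\|=1}\|J\Psi_\chi-\chi\Omega\|\to0.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
We first show that, for admissible $S\le A\sqrt N+2$ and all $S'$,
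\begin{equation}\label{eq:lip}
E_N(S)\le E_N(S')+N^{-1/4}|S'-S|.
\end{equation}
Choose $S'$ to minimize the right side. By Proposition \ref{prop:coer} a), $E_N(S')\le E_N(S)\le E_N+C$. A lowest eigenvector $\Psi$ of spin $S'$ satisfies \eqref{eq:loc}, so $S'$ is admissible.

Suppose that $S'\ne S$, and let $S''=S'\pm2$ be one step closer to $S$. By minimality, $E_N(S'')\ge E_N(S')+2N^{-1/4}$. Hence $H_N-E_N(S')\ge cN^{-1/4}\cW$ in the sector $S''$. Take $\Xi=\1_{S''}Q_e\Psi$, with $e$ from \eqref{eq:raise}. Lemma \ref{lm:obs} c) gives
\[
cN^{-1/4}\|\Xi\|_*^2\le\langle\Xi,[H_N,Q_e]\Psi\rangle\le CN^{1/2}\|\Xi\|_*.
\]
Thus $\|\Xi\|\le CN^{3/4}$, which contradicts \eqref{eq:raise}. So $S'=S$, and \eqref{eq:lip} holds.

By \eqref{eq:lip}, the subspace in a) is non-trivial for admissible $S'$. Also by \eqref{eq:lip}, every eigenvector in it satisfies \eqref{eq:loc}. Lemma \ref{lm:vac} excludes inadmissible $S'$. For admissible $S'$, it shows that $J$ maps each highest weight eigenvector close to the same one-dimensional space. There cannot be two orthogonal such vectors, which proves a).

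For b), choose the phase of the equivariant isometry in each degree so that $\langle J\Psi_\chi,\chi\Omega\rangle\ge0$. By Schur's lemma, the error in \eqref{eq:close} is the same for all unit vectors of a given degree. It is uniformly $o(1)$ by Lemma \ref{lm:vac}, and errors from different degrees are orthogonal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} a)]
Let $S\le A\sqrt N$ be admissible; the constants below are uniform in such $S$. On the lowest multiplet of spin $S$, the operator $H_N'$ equals
\[
r(S)=E_N(S)-E_N-\frac{g_1}{2N}S(S+1).
\]
Let $\Psi$ be a unit vector in this multiplet. Choose $e$ as in \eqref{eq:raise} for the plus sign, and put
\[
Q=Q_e,\qquad\wt Q=\wt Q_e,\qquad\cE=[H_N',\wt Q]=O_*(1).
\]
Let $\cP^{(S')}$ project onto the lowest multiplet of spin $S'$. Set $\cP=\cP^{(S-2)}+\cP^{(S)}+\cP^{(S+2)}$, omitting the first term if $S\le1$.

By Lemma \ref{lm:gap} a), $\Xi=(1-\cP)Q\Psi$ lies in a spectral subspace on which $H_N-E_N(S)\ge c\cW$. Therefore
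\[
c\|\Xi\|_*^2\le\langle\Xi,[H_N,Q]\Psi\rangle\le CN^{1/2}\|\Xi\|_*.
\]
Since $\wt Q-Q=O_*(1)$, it follows that
\begin{equation}\label{eq:proj}
\|Q\Psi-\cP\wt Q\Psi\|_*\le CN^{1/2}.
\end{equation}
Put $w_\pm=N^{-2}\|\cP^{(S\pm2)}\wt Q\Psi\|^2$, with $w_-=0$ if $S\le1$. By \eqref{eq:raise} and \eqref{eq:proj}, $w_+\ge c$ and $w_-\le C$. The identity
\begin{equation}\label{eq:el}
\cP^{(S')}\cE\Psi=\big(r(S')-r(S)\big)\cP^{(S')}\wt Q\Psi
\end{equation}
gives a first bound,
\begin{equation}\label{eq:first}
|r(S+2)-r(S)|\le C/N.
\end{equation}

For small $S$, this error is as large as the level spacing. To improve it, consider
\[
\phi(\theta)=\langle e^{\ii\theta Q}\Psi,\cE e^{\ii\theta Q}\Psi\rangle.
\]
Since $[H_N,Q]=O_*(N^{1/2})$, Gr\"onwall's lemma gives $\|e^{\ii\theta Q}\Psi\|_*\le C$ for $|\theta|\le N^{-1/2}$. So $|\phi|\le C$ on this interval.

The commutator $\cE$ is a sum of one-, two- and three-body operators, and $Q$ is the second quantization of a projection. Hence $e^{3\ii\theta}\phi(\theta)$ is a polynomial of degree at most six in $e^{\ii\theta}$. Lagrange interpolation at seven equally spaced values of $\theta$ in the interval yields $|\phi'(0)|\le CN^{1/2}$. Since $\cE^*=-\cE$, this says that
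\[
|\operatorname{Re}\langle Q\Psi,\cE\Psi\rangle|\le CN^{1/2}.
\]
By \eqref{eq:proj}, we may replace $Q\Psi$ here by $\cP\wt Q\Psi$. Then \eqref{eq:el} gives
\[
\big|w_+\big(r(S+2)-r(S)\big)-w_-\big(r(S)-r(S-2)\big)\big|\le CN^{-3/2}.
\]
The second term is absent for $S=S_N$. Induction on $S$ therefore shows that
\begin{equation}\label{eq:second}
|r(S+2)-r(S)|\le C_SN^{-3/2}.
\end{equation}

We now have
\[
E_N(S+2)-E_N(S)=\frac{g_1(2S+3)}N+r(S+2)-r(S)>0
\]
for large $N$. Here we use \eqref{eq:first} for $S$ above a fixed constant, and \eqref{eq:second} below it. By Lemma \ref{lm:vac} and \eqref{eq:coer}, a ground state of definite spin has admissible spin at most $C\sqrt N$. Taking $A\ge C$, we conclude that this spin is $S_N$. Lemma \ref{lm:gap} gives the statements about multiplets, and summing \eqref{eq:first} and \eqref{eq:second} gives \eqref{eq:tower}.
\end{proof}

\section{Excitation spectrum}

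We now prove Theorem \ref{thm:main} b). The next lemma builds the excited states from the tower, one quantum at a time.

\begin{lemma}\label{lm:ind}
Let $\lambda$ be an eigenvalue of $\bH$.
\begin{enumerate}[a)]
\item For every $\zeta$, we have $\|\bQ_\lambda J(H_N'-\lambda)\cP_\zeta\|\to0$.
\item For every $A$ there is $\zeta$ such that $\|(1-J\cP_\zeta J^*)\,\bQ_\lambda\1(\vS^2\le AN)\|\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use induction over the discrete set of eigenvalues. All errors $o(1)$ are uniform over unit vectors in the subspaces considered.

Let $\lambda=0$. Part b) follows from \eqref{eq:close} and Proposition \ref{prop:coer} a). For a), note that only spins $S\le C\sqrt N$ occur in $\ran\cP_\zeta$. For normalized $\chi$ with such degrees, \eqref{eq:tower} gives $\|H_N'\Psi_\chi\|\le CN^{-1/2}$. So for $\Psi\in\ran\cP_\zeta$,
\[
\langle\chi\Omega,JH_N'\Psi\rangle=\langle H_N'\Psi_\chi,\Psi\rangle+o(1)=o(1).
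\]

Now let $\lambda>0$. For $\Psi\in\ran\cP_\zeta$, Lemma \ref{lm:obs} b) gives
\[
\wh d_{p\mu}J(H_N'-\lambda)\Psi=J\big(H_N'-(\lambda-\epsilon_{p\mu})\big)\cP_{\zeta'}d_{p\mu}\Psi+o(1).
\]
The vectors $\cP_{\zeta'}d_{p\mu}\Psi$ are uniformly bounded. Part a) follows from \eqref{eq:ladder} and the induction hypothesis.

For b), let $\xi\in\ran\bQ_\lambda\1(\vS^2\le AN)$. By \eqref{eq:ladder}, $\xi$ is a fixed finite linear combination of vectors $\wh d_{p\mu}^{\,*}\xi'$, where $\xi'=\wh d_{p\mu}\xi\in\ran\bQ_{\lambda-\epsilon_{p\mu}}$. The spins in $\xi'$ exceed those in $\xi$ by at most one. By induction, $\xi'=J\Psi+o(1)$ for some $\Psi\in\ran\cP_\zeta$.

Both $\|\cN_+\xi'\|$ and $\|\cN_+\Psi\|$ are bounded. Interpolation gives $\|(\cN_++1)^{1/2}(\xi'-J\Psi)\|=o(1)$. Hence
\[
\wh d_{p\mu}^{\,*}\xi'=\wh d_{p\mu}^{\,*}J\Psi+o(1)=J\cP_{\zeta'}d_{p\mu}^*\Psi+o(1),
\]
again by Lemma \ref{lm:obs} b).
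\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} b)]
On $\ran\cP_\zeta$, the commuting operators $H_N'$ and $\vS^2/N$ are uniformly bounded. Also, $\vS^2$ commutes with $J$ and $\bQ_\lambda$. Approximating $f$ by polynomials, we deduce from Lemma \ref{lm:ind} a) that
\[
\big\|\bQ_\lambda\big(Jf(H_N-E_N)-f(\bH_N)J\big)\cP_\zeta\big\|\to0.
\]
Sum over $\lambda\le R$. For large $R$, we have $\1(\bH>R)f(\bH_N)=0$. By \eqref{eq:tight} and \eqref{eq:coer}, $\|\1(\bH>R)J\cP_\zeta\|\to0$ as $R\to\infty$, uniformly in $N$. Therefore
\[
\big\|\big(Jf(H_N-E_N)-f(\bH_N)J\big)\cP_\zeta J^*\big\|\to0.
\]
For large $\zeta$, we have $f(H_N-E_N)\cP_\zeta=f(H_N-E_N)$. Lemma \ref{lm:ind} b) gives $\|f(\bH_N)(1-J\cP_\zeta J^*)\|\to0$. This proves \eqref{eq:spec}.
\end{proof}

\section{Reduced density matrices}

It remains to prove Theorem \ref{thm:main} c). We use the cutoff argument of \cite{BLN}, with all traces divided by $N$. Assume first that $\beta<\infty$.

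We begin with the effective Hamiltonian. Fix $n\in\bS^2$, and let $\cF_\lambda$ be the eigenspace of $\bH(n)$ with eigenvalue $\lambda$. The representation of $SO(3)$ on $\ran\bQ_\lambda$ is induced from the subgroup $O(2)$ that preserves $\{\pm n\}$. This subgroup acts on $\cF_\lambda$ by spin rotations, with an extra factor $(-1)^{N-\cN_+}$ for elements that reverse $n$. By Frobenius reciprocity, each spin $S$ occurs at most $\dim\cF_\lambda$ times. In particular,
\begin{equation}\label{eq:trH}
\tr e^{-\beta\bH_N}\le C_\beta N.
\end{equation}

Restricted to $O(2)$, the spin-$S$ representation contains the two-dimensional representations of helicities $\pm1,\dots,\pm S$ once each. It also contains one of the two characters, according to the parity of $S$. So spins $S$ and $S+1$ together contain each irreducible representation of helicity at most $S$ as often as its dimension. Let $O$ be a bounded function of $\cN_p$. For all sufficiently large $S$, depending only on $\lambda$, it follows that
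\[
\frac{\tr(O\bQ_\lambda\1_S)}{2S+1}+\frac{\tr(O\bQ_\lambda\1_{S+1})}{2S+3}=\tr_{\cF_+}\big(O\,\1(\bH(n)=\lambda)\big).
\]
The sum of $(2S+1)e^{-\beta g_1S(S+1)/2N}$ over either parity of $S$ is $(1+o(1))N/(\beta g_1)$. Dominated convergence in $\lambda$ gives
\begin{equation}\label{eq:efftr}
\frac{\beta g_1}N\tr\big(Oe^{-\beta\bH_N}\big)\to\tr_{\cF_+}\big(Oe^{-\beta\bH(n)}\big).
\end{equation}

For $H_N$, the coercivity bound \eqref{eq:coer} and the min-max principle imply
\[
\tr e^{-\beta(H_N-E_N)}\le C\sum_{l\ge0}(2l+1)e^{-c\beta l^2/N}\prod_{p\in\Lambda_+^*}\big(1-e^{-c\beta|p|^{1/2}}\big)^{-3}\le C_\beta N
\]
for every $\beta>0$. Consequently,
\begin{equation}\label{eq:tail}
\tr\cP_\zeta\le C_\zeta N,\qquad\tr\big(\cW(1-\cP_\zeta)e^{-\beta(H_N-E_N)}\big)\le CNe^{-\beta\zeta/2},
\end{equation}
with $C$ independent of $\zeta$. By \eqref{eq:trH}, the same bounds hold for $\bH_N$.

Apply \eqref{eq:spec} to a continuous truncation of $e^{-\beta x}$ at $x=\zeta$. Both operators then have rank $O(N)$, so their difference has trace norm $o(N)$. Letting $\zeta\to\infty$ after $N\to\infty$, we obtain
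\begin{equation}\label{eq:gibbs}
N^{-1}\tr\big|Je^{-\beta(H_N-E_N)}J^*-e^{-\beta\bH_N}\big|\to0.
\end{equation}
With \eqref{eq:efftr} for $O=1$, this proves \eqref{eq:Z}. In view of \eqref{eq:tail}, it also gives
\begin{equation}\label{eq:W}
\tr(\cW\rho_N)\le C.
\end{equation}

Next, \eqref{eq:efftr} and \eqref{eq:gibbs} show that the distribution of $\cN_p$ in $\rho_N$ converges to its distribution in the Gibbs state of $\bH(n)$. Lemma \ref{lm:obs} a), \eqref{eq:coer} and \eqref{eq:tail} give
\[
\tr\big(\cN_p\1(\cN_p>R)\rho_N\big)\le C_\zeta/R+Ce^{-\beta\zeta/2},
\]
so the means converge as well. Each of the three Bogoliubov modes contributes
\[
\sinh^2(\nu_{p\mu})+\frac{\cosh(2\nu_{p\mu})}{e^{\beta\epsilon_{p\mu}}-1}=m_{p\mu}.
\]
Hence
\begin{equation}\label{eq:np}
\tr(\cN_p\rho_N)\to m_p\qquad\text{for every }p\in\Lambda_+^*.
\end{equation}
For $\beta=\infty$, the bound \eqref{eq:W} is trivial, and \eqref{eq:np} follows from Theorem \ref{thm:main} a), \eqref{eq:close} and Lemma \ref{lm:obs} a). The rest of the proof applies to all $0<\beta\le\infty$.

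The state $\rho_N$ is invariant under translations and spin rotations. Thus
\[
N\rho_N^{(1)}=\sum_{p\in2\pi\bZ^3}\tr(\cN_p\rho_N)\,|\ph_p\rangle\langle\ph_p|\otimes\frac{\1_{\bC^3}}3.
\]
By \eqref{eq:W} and \eqref{eq:coer}, $\tr(\cN_{>K}\rho_N)\le CK^{-1/2}$ with $C$ independent of $K$. So \eqref{eq:np} holds in $\ell^1(\Lambda_+^*)$. The coefficient of the zero mode is fixed by $\tr\rho_N^{(1)}=1$. This proves \eqref{eq:1pd}.

Finally, let $P_0=|\ph_0\rangle\langle\ph_0|\otimes\1_{\bC^3}$. We have
\[
\tr\big((1-P_0^{\otimes k})\rho_N^{(k)}\big)\le kN^{-1}\tr(\cN_+\rho_N)\to0.
\]
By positivity, $\rho_N^{(k)}-P_0^{\otimes k}\rho_N^{(k)}P_0^{\otimes k}$ tends to zero in trace norm. The remaining block is a matrix of fixed size. By Lemma \ref{lm:sub} and \eqref{eq:W}, its entries are, up to $o(1)$, the expectations of the monomials $n_{\alpha_1}\cdots n_{\alpha_{2k}}$ in $J\rho_NJ^*$. By rotation invariance, $n$ is uniformly distributed in this state. This proves \eqref{eq:kpd} and completes the proof of Theorem \ref{thm:main}. \qed

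\end{document}
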